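\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}

\title{The critical size of an overtwisted neighborhood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly how thick a neighborhood of the standard overtwisted $\R^3$ must be in order to be overtwisted in higher dimensions. Its product with a polydisk is overtwisted if the area of every factor exceeds the action of the shortest closed Reeb orbit. Otherwise, all compact subsets of the product embed into standard contact space. This answers a question of Nakamura and del Pino. The threshold is the one predicted by holomorphic planes.
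\end{abstract}

\maketitle

\section{Introduction}

A basic problem in contact topology is to locate the line separating tight structures from overtwisted ones, and to decide how much of that line holomorphic curves can see. They always see one side of it. A closed overtwisted manifold carries a holomorphic plane asymptotic to a Reeb orbit \cite{Hof,AH}. Its contact homology is zero \cite{BvK,CMP}, so it is \emph{algebraically overtwisted} in the terminology of \cite{BN}. In dimension $3$ this property is strictly weaker than overtwistedness. Avdek \cite{Avd} found the first tight examples, Li and Zhou \cite{LZ} found many more, and the conjecture made in \cite{LZ} has since been proved in \cite{ALZ}.

In higher dimensions the line can be crossed by varying a real parameter. Let $D(a)\subset\C$ be the open disk of area $a$, let $P(a_1,\dots,a_n)=D(a_1)\times\dots\times D(a_n)$, and let $\lambda_\st=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$. Suppose that $(Y,\alpha)$ is overtwisted. Niederkr\"uger and Presas \cite{NP} discovered that $(Y\times D(a),\alpha+\lambda_\st)$ obstructs fillability when $a$ is large. Casals, Murphy and Presas \cite{CMP} proved that it is then overtwisted in the sense of \cite{BEM}. On the other hand, Hern\'andez-Corbato, Mart\'in-Merch\'an and Presas \cite{HMP} showed that it is tight when $Y$ is closed and $a$ is small. So there is a critical area. To our knowledge, it has not been computed for any contact form.

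The basic case is $\R^3$ with
\[
\alpha_\ot=\cos\rho\,dz+\rho\sin\rho\,d\phi .
\]
It contains the overtwisted disk $\Delta_\ot=\{z=0,\ \rho\le\pi\}$, and its shortest closed Reeb orbit has action
\[
C^*=2\pi\max_{0\le\rho\le\pi}\rho\sin\rho=11.43\ldots
\]
The best estimate so far is due to Nakamura and del Pino \cite{NdP}, building on \cite{CN}. They prove that factors of area $2C^*$ suffice for overtwistedness, and they ask for the optimal value. We show that it is half of theirs.

\begin{theorem}\label{thm:main}
Let $n\ge1$, and equip $\R^3\times P(a_1,\dots,a_n)$ with the contact form $\alpha_\ot+\lambda_\st$.
\begin{enumerate}
\item If $\min a_i>C^*$, then it is overtwisted.
\item If $\min a_i\le C^*$, then every compact subset has a neighborhood which embeds into the standard contact $\R^{2n+3}$. In particular, it is tight.
\end{enumerate}
\end{theorem}

The next statement answers the question of \cite[\S1.3]{NdP} in the form in which it was asked. It also shows that, in this family, contact homology detects overtwistedness exactly.

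\begin{corollary}\label{cor:germ}
For the germ of $\ker(\alpha_\ot+\sum y_i\,dx_i)$ along $\Delta_\ot\times([-1,1]\times[-\frac C2,\frac C2])^n$, the following are equivalent.
\begin{enumerate}
\item $C\ge C^*/2$.
\item The germ is overtwisted.
\item Every closed contact manifold containing the germ is algebraically overtwisted.
\item The germ does not embed into the standard contact sphere.
\end{enumerate}
\end{corollary}

Both bounds have versions for general contact forms. By an overtwisted disk $\Delta$ in a contact $3$-manifold $(Y,\alpha)$ we mean the image of $\Delta_\ot$ under a contact embedding of one of its neighborhoods. We put $c(\Delta)=2\pi\max_\Delta\alpha(\partial_\phi)$, so that $c(\Delta_\ot)=C^*$. This number bounds the energy of the holomorphic disks in Hofer's argument \cite{Hof}.

\begin{theorem}\label{thm:upper}
Let $\Delta$ be an overtwisted disk in $(Y,\alpha)$. Let $\Omega\subset\R^{2n}$ be a product of closed disks or of closed rectangles, as in \S\ref{ss:products}, each of area at least $c(\Delta)$. Then every neighborhood of $\Delta\times\Omega$ in $Y\times\R^{2n}$ is overtwisted.
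\end{theorem}

We write $\cA(\gamma)$ for the action of a closed Reeb orbit and $\hat\mu(\gamma)$ for its mean Conley--Zehnder index.

\begin{theorem}\label{thm:lower}
Let $(Y^{2m+1},\alpha)$ be a closed contact manifold whose first Chern class vanishes on $\pi_2(Y)$. Suppose that every contractible closed Reeb orbit satisfies
\begin{equation}\label{eq:hyp}
\hat\mu(\gamma)+2m-2\le2\lfloor\cA(\gamma)/a\rfloor .
\end{equation}
Then $Y\times D(a)\times\C^{n-1}$ is tight for every $n\ge1$.
\end{theorem}

These two bounds also meet on closed manifolds. For odd $k\ge3$, let $Y_k\cong S^1\times S^2$ be obtained from $\{\rho\le k\pi\}\subset(\R^3,\alpha_\ot)$ by making $z$ periodic and collapsing the $\phi$-circles on the boundary.

\begin{corollary}\label{cor:closed}
$Y_k\times P(a_1,\dots,a_n)$ is overtwisted if and only if $\min a_i>C^*$.
\end{corollary}

According to \cite{NdP}, Ajij, Eliashberg, Mj, Pancholi and Polterovich have announced a lower bound based on contact homology. We have not seen that work, and it may overlap with Theorem~\ref{thm:lower}.

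Our results do not characterize overtwistedness in general. They also leave the case of round balls open, where they only place the critical capacity between $C^*$ and $nC^*$.

\begin{question}
Let $n\ge2$. Is the product of $(\R^3,\alpha_\ot)$ with a $2n$-ball of capacity greater than $C^*$ always overtwisted?
\end{question}

The proof of Theorem~\ref{thm:upper} adapts two ideas of Eliashberg, Kim and Polterovich \cite{EKP}. Contractible loops of contactomorphisms deform fibered domains, and conjugation can make the Hamiltonian of a loop large. Our loop is the rotation of the overtwisted disk. It is non-negative on a tight tube which contains the interior of the disk. If a factor has area greater than $c(\Delta)$, there is room to remove this loop from the Reeb flow and to put back a conjugate of it with a huge Hamiltonian. This makes the factor as large as we like.

Theorem~\ref{thm:main}(2) comes from an explicit embedding. It combines a twist map from \cite{EKP} with a spiral, in the spirit of the wrapping construction of Lalonde and McDuff \cite{LM}. Holomorphic curves are used directly only in \S\ref{s:closed}.

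\section{Loops and fibered domains}

\subsection{Products}\label{ss:products}
Contact structures are cooriented, and contact embeddings preserve coorientations. Let $SM$ be the symplectization of a contact manifold $M$, with tautological $1$-form $\Lambda$. Contact embeddings lift to symplectizations, and we use the same letter for the lift.

A \emph{Hamiltonian} is a function on $SM$ which is homogeneous of degree one. The Hamiltonian of a contact isotopy is the value of $\Lambda$ on its generating vector field. If $\varphi_q$ and $\psi_q$ have Hamiltonians $H_q$ and $K_q$, then $\varphi_q\psi_q$ has Hamiltonian
\begin{equation}\label{eq:comp}
H_q+K_q\circ\varphi_q^{-1}.
\end{equation}
A contact form $\alpha$ determines a positive Hamiltonian $r_\alpha$ by $\Lambda=r_\alpha\alpha$. It generates the Reeb flow.

Let $\lambda$ be $\lambda_\st$ or $\pm\sum y_i\,dx_i$. The symplectization of $(M\times\R^{2n},\alpha+\lambda)$ is $(SM\times\R^{2n},\Lambda+\lambda)$, where $\R_+$ acts on the second factor by the Liouville flow. Hence $M\times\R^{2n}$ does not depend on $\alpha$, and a contact embedding $e$ of $M$ induces a contact embedding $e\times\id$. We describe subsets of $M\times\R^{2n}$ by homogeneous inequalities. For instance,
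\[
(M,\alpha)\times D(a)=\{\pi|w|^2<a\,r_\alpha\}.
\]
Products of disks are centered at the origin and carry $\lambda_\st$. Products of rectangles $I_i\times J_i$ carry $\sum y_i\,dx_i$ and have $0\in J_i$.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item If $\Omega$ is such a product and $r_{\alpha'}\le r_\alpha$, then $(M,\alpha')\times\Omega\subset(M,\alpha)\times\Omega$.
\item Suppose that the Reeb flow of $\alpha$ is complete. Then the product of $(M,\alpha)$ with simply connected open planar domains depends, up to strict contactomorphism, only on their areas.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\Omega$ is invariant under the backward Liouville flow. For (2), choose a symplectomorphism $\varphi$ between the two products of domains, and write $\varphi^*\lambda'=\lambda+dS$. If $R^t$ is the Reeb flow, then $(x,w)\mapsto(R^{-S(w)}x,\varphi(w))$ pulls $\alpha+\lambda'$ back to $\alpha+\lambda$.
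\end{proof}

\subsection{Tubes}
Put $\theta=\phi/2\pi\in\R/\Z$. A \emph{tube} is the product of $\R_z$ with an open disk or with the plane, carrying a contact form $f(\rho)\,dz+g(\rho)\,d\theta$ with $f(0)>0$ and $g''(0)>0$. For $\alpha_\ot$ we have $g=2\pi\rho\sin\rho$. Let
\[
F=\Lambda(\partial_z),\qquad G=\Lambda(\partial_\theta).
\]
Thus $G$ generates the rotation of the tube, with period $1$. Off the axis, $\Lambda=F\,dz+G\,d\theta$. Near the axis, $\Lambda=F\,dz+\lambda_\st(x)$ with $x=\sqrt{G/\pi}\,e^{2\pi i\theta}$.

The contact condition says that the continuous argument $\vartheta$ of $F+iG$, normalized to vanish on the axis, increases with $\rho$. As a contact manifold, a tube is determined by the range of $\vartheta$. The tube $\{\vartheta<\pi/2\}$ is the standard $\R^3$. We set
\[
T=\{\vartheta<\pi\},\qquad N=\{\vartheta<5\pi/4\}.
\]
The tube $N$ is overtwisted. Its subset $T$ is the union of the axis and $\{G>0\}$. The \emph{stretch} and the \emph{shear}
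\[
\sigma_\delta\colon(z,F)\mapsto(z/\delta,\delta F),\qquad(\theta,F)\mapsto(\theta+mz,F-mG)
\]
leave the remaining coordinates unchanged, preserve $\Lambda$, and extend over the axis.

\begin{lemma}\label{lem:T}
$T$ is an increasing union of copies of the standard $\R^3$.
\end{lemma}

\begin{proof}
The subsets $T\cap\{F+jG>0\}$, $j\ge1$, exhaust $T$. A shear takes each of them to $\{\vartheta<\pi/2\}$.
\end{proof}

\subsection{Conjugating a loop}
Write $M^+$ for the contact manifold whose symplectization is $SM\times(0,1)_q\times(0,\infty)_p$, with the form $\Lambda-p\,dq$. The following lemma is a variant of the squeezing construction of \cite{EKP}.

\begin{lemma}\label{lem:conj}
Let $M$ carry a contact circle action $\tau_q$, $q\in\R/\Z$, with Hamiltonian $G\ge0$. Let $L>L_-\ge0$ be Hamiltonians, where $L$ is invariant and has a complete flow $\chi_q$. Let $\psi_s$ be a compactly supported contact isotopy with $\psi_0=\id$. Then for every $s\ge0$ there is a contactomorphism $\Phi_s$ of $M^+$ which maps
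\[
\{p<L+G\circ\psi_s^{-1}\circ\chi_q^{-1}\}\quad\text{onto}\quad\{p<L+G\}.
\]
It is the identity near $\{p\le L_-\}$ and over the complement of a compact subset of $M$.
\end{lemma}

\begin{proof}
Consider the paths
\[
\varphi^s_q=\chi_q\,\psi_s\tau_q\psi_s^{-1},\qquad q\in[0,1].
\]
They all start at $\id$ and end at $\chi_1$. By \eqref{eq:comp}, their Hamiltonians are
\[
H^s_q=L+G\circ\psi_s^{-1}\circ\chi_q^{-1}\ \ge\ L .
\]
Since $\chi_q$ commutes with the circle action, $H^0_q=L+G$.

The maps $\ell^s_q=\varphi^s_q(\varphi^0_q)^{-1}$ are compactly supported, and they equal the identity for $q=0,1$. Define a diffeomorphism of $SM\times[0,1]\times\R$ by
\[
\Psi_s(x,q,p)=\bigl(\ell^s_q(x),\ q,\ p+H^s_q(\ell^s_q(x))-H^0_q(x)\bigr).
\]
By \eqref{eq:comp}, the term added to $p$ is the Hamiltonian of the path $q\mapsto\ell^s_q$, evaluated at $\ell^s_q(x)$. Therefore $\Psi_s$ preserves $\Lambda-p\,dq$. It is a contact isotopy, and it takes the graph $\{p=H^0\}$ to the graph $\{p=H^s\}$. Its Hamiltonian $K_s$ is that of $s\mapsto\ell^s_q$. In particular, $K_s$ vanishes at $q=0,1$ and outside a compact subset of $M$.

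Let $s$ range over a compact interval. All the graphs lie in $\{p\ge L\}$. We may therefore multiply $K_s$ by a scale invariant function which equals $1$ near the graphs, and which vanishes near $\{p\le L_-\}$ and where $p/L$ is large. The new Hamiltonian has compact support. Its flow is tangent to $\{q=0\}$ and $\{q=1\}$, because the Hamiltonian vanishes there. This flow fixes a neighborhood of $\{p\le L_-\}$ and agrees with $\Psi_s$ on $\{p=H^0\}$. Hence it maps $\{0<p<H^0\}$ onto $\{0<p<H^s\}$. Take $\Phi_s$ to be its inverse.
\end{proof}

\section{Large polydisks}

Fix $t>1$, and consider on $SN$ the positive Hamiltonian
\[
H=\sqrt{F^2+t^2G^2}.
\]
Let $\alpha_H$ be the contact form with $r_{\alpha_H}=H$. Its Reeb flow is complete and preserves $F$ and $G$. Put $\epsilon=\frac12(1-1/t)$, so that
\begin{equation}\label{eq:room}
2\epsilon H+G\le H .
\end{equation}
This inequality is the only place where we use $t>1$.

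Let $E_0=N$ and $E_{k+1}=E_k^+$. Thus $E_k$ has coordinates $q_i\in(0,1)$ and $p_i>0$ for $1\le i\le k$. We regard $F$, $G$ and $H$ as Hamiltonians on $E_k$, and define the open subsets
\[
W_k=\{p_i<H\text{ for all }i\},\qquad A_k=\{p_i<\epsilon H\text{ for all }i\}\subset W_k .
\]
Then $W_k$ is the product of $(N,\alpha_H)$ with $k$ squares of area $1$. Let $T_k\subset E_k$ be the part lying over $T$. It is the union of $\{G>0\}$ and the fixed set of the rotation. So it is preserved by every contact flow which commutes with the rotation.

\begin{lemma}\label{lem:contract}
Let $K\subset T_k$ be compact and let $x_0\in T_k$. There is a contact flow $c_s$, compactly supported in $T_k$, such that as $s\to\infty$ the sets $c_s(K)$ converge to $x_0$ and the conformal factor of $c_s$ tends to $0$ uniformly on $K$.
\end{lemma}

\begin{proof}
The strip $(0,1)\times(0,\infty)$ has infinite area. By Lemmas~\ref{lem:T} and \ref{lem:basic}(2), $T_k$ is an increasing union of copies of the standard $\R^{2k+3}$. Choose a copy containing $K$ and $x_0$, with origin at $x_0$. Cut off the Hamiltonian of the standard contraction outside a large ball.
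\end{proof}

\begin{proposition}\label{prop:engulf}
Let $A\subset A_k$ and $K\subset T_k$ be compact. There is a contact embedding $e$ of a neighborhood of $A\cup K$ into $W_k$ which is the identity near $A$ and satisfies $e(K)\subset T_k$.
\end{proposition}

\begin{proof}
We use induction on $k$. The case $k=0$ is trivial, since $A_0=W_0=E_0$. Let $A\subset A_{k+1}$ and $K\subset T_{k+1}$ be compact, and let $\bar A\subset A_k$ and $\bar K\subset T_k$ be their projections. We write $(q,p)$ for the last pair of coordinates.

\smallskip
\emph{Step 1. Applying the inductive hypothesis.}
Choose a rotation invariant function $\beta\colon A_k\to[0,1]$ which has compact support and equals $1$ on $\bar A$. Put $L_-=\epsilon\beta H$. Its flow $\chi^0_q$ preserves $T_k$. Choose a compact set $K_1\subset T_k$ whose interior contains $(\chi^0_q)^{-1}(\bar K)$ for all $q\in[0,1]$. Choose also a point $x_0\in A_k$ at which $G>0$.

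Let $c_s$ be the flow given by Lemma~\ref{lem:contract} for $K_1$ and $x_0$. Let $K_2\subset T_k$ be a compact set containing $K_1$ and the support of $c_s$. Apply the inductive hypothesis to the pair
\[
\supp\beta\cup\{x_0\}\subset A_k,\qquad K_2\subset T_k,
\]
and call the resulting embedding $e$.

\smallskip
\emph{Step 2. The data for Lemma~\ref{lem:conj}.}
Let $M=W_k\cap T_k$. The rotation acts on $M$ with Hamiltonian $G\ge0$. The flow $\psi_s=e\,c_{-s}\,e^{-1}$, extended by the identity, is compactly supported in $M$.

As $s\to\infty$, the map $\psi_s^{-1}$ contracts $e(K_1)$ to $x_0$, with conformal factor tending to $0$. Its lift therefore moves the points over $e(K_1)$ arbitrarily high in the symplectization. Since $G>0$ over $x_0$, we obtain
\begin{equation}\label{eq:huge}
\frac{G\circ\psi_s^{-1}}{H}\longrightarrow\infty\qquad\text{uniformly on }e(K_1).
\end{equation}

The embedding $e$ is injective and is the identity near $\supp\beta$. Hence it commutes with $\chi^0_q$ on $\bar K$, and $(\chi^0_q)^{-1}(e(\bar K))$ lies in the interior of $e(K_1)$ for $q\in[0,1]$. Now put $L=L_-+\eta H$ with $0<\eta\le\epsilon$. Its flow $\chi_q$ is complete on $M$. If $\eta$ is small, then by continuity
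\begin{equation}\label{eq:orbit}
\chi_q^{-1}(e(\bar K))\subset e(K_1)\qquad\text{for all }q\in[0,1].
\end{equation}

\smallskip
\emph{Step 3. The embedding.}
Let $\Phi_s$ be given by Lemma~\ref{lem:conj}, and extend it by the identity to $W_k^+$. By \eqref{eq:huge} and \eqref{eq:orbit}, for large $s$ the compact set $(e\times\id)(K)$ is contained in
\[
\{p<G\circ\psi_s^{-1}\circ\chi_q^{-1}\}\subset M^+ .
\]
So $e'=\Phi_s\circ(e\times\id)$ maps $K$ into the subset $\{p<L+G\}$ of $M^+$. By \eqref{eq:room}, this subset is contained in $W_{k+1}\cap T_{k+1}$. On $A$ we have $p<\epsilon H=L_-$, so both $e\times\id$ and $\Phi_s$ are the identity near $A$. Thus $e'$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:model}
For all $t>1$ and $n\ge1$, the contact manifold $W_n$ is overtwisted.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(2), $E_n$ is contactomorphic to $(N\times\C^n,\alpha_H+\lambda_\st)$. The product of an overtwisted $\R^3$ with $\C^n$ is overtwisted \cite[Theorem 1.1]{CMP}. So some compact set $B\subset E_n$ has overtwisted interior.

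For $\delta\ge1$, the stretch $\sigma_\delta$ maps $E_n$ into itself. It preserves $T_n$ and the coordinates $p_i$, and it multiplies $F$ by $\delta$. On the compact set $B\setminus T_n$ we have $F\ne0$. Since $H\ge|F|$, replacing $B$ by $\sigma_\delta(B)$ for large $\delta$ gives $B\setminus T_n\subset A_n$. Then $B\subset A\cup K$ for some compact sets $A\subset A_n$ and $K\subset T_n$. By Proposition~\ref{prop:engulf}, $B$ embeds into $W_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Use the coordinates $(z,\rho,\theta)$ near $\Delta$. Along $\Delta$ we have $0\le G\le c(\Delta)\,r_\alpha$. The given neighborhood contains a product $Q\times\Omega'$, where
\[
Q=\{|z|\le b,\ \rho\le\pi+b\}
\]
for some $b>0$, and $\Omega'$ is an open product whose factors all have area at least some $a>c(\Delta)$.

Choose $t>1$ with $t\,c(\Delta)<a$. After decreasing $b$, we have $t|G|<a\,r_\alpha$ over $Q$. Hence for all small $\delta>0$,
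\[
H\circ\sigma_\delta=\sqrt{\delta^2F^2+t^2G^2}\le a\,r_\alpha\qquad\text{over }Q .
\]
For small $\delta$, the set $\sigma_\delta(Q)$ contains $N\cap\{|z|<b/\delta\}$. By Lemma~\ref{lem:basic}(1), the given neighborhood contains a copy of
\[
\bigl(N\cap\{|z|<b/\delta\},\,a\,\alpha_H\bigr)\times\Omega' .
\]
Letting $\delta\to0$, we see that it contains a copy of every compact subset of $(N,a\,\alpha_H)\times\Omega'$. By Lemma~\ref{lem:basic}(2) and a rescaling, the latter contains $W_n$. The theorem now follows from Proposition~\ref{prop:model}.
\end{proof}

\section{Small polydisks}

\begin{proposition}\label{prop:embed}
Let $Y$ be a tube with contact form $\alpha=f\,dz+g\,d\theta$. Suppose there is $m\in\R$ such that $g\ge a$ at every point where $f=mg$ and $g>0$. Then every compact subset of $Y\times D(a)\times\C^{n-1}$ has a neighborhood which embeds into the standard $\R^{2n+3}$.
\end{proposition}

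\begin{proof}
It suffices to treat $n=1$, because the product of the standard $\R^5$ with $\C^{n-1}$ is standard. After a shear we may assume $m=0$. Let $U=\{\pi|w|^2<a\,r_\alpha\}\subset SY\times\C$, and let $B\subset U$ be the cone over a compact set. By Lemma~\ref{lem:T}, it is enough to embed the interior of $B$ into $ST\times\C$, preserving the Liouville forms.

\smallskip
\emph{Step 1. Twisted coordinates.}
Put $\mu=G-\pi|w|^2$ and, off the axis, $u=e^{2\pi i\theta}w$. Then
\begin{equation}\label{eq:twist}
\Lambda+\lambda_\st(w)=F\,dz+\mu\,d\theta+\lambda_\st(u).
\end{equation}
On $U\cap\{F=0\}$ the function $\mu$ has the same sign as $G$. This is clear where $G<0$. Where $G>0$, the hypothesis gives $G\ge a\,r_\alpha>\pi|w|^2$.

It follows that $F+i\mu$ has no zero on $U$. Write $F+i\mu=Re^{iv}$, where $v$ is continuous and equals $\vartheta$ on $\{w=0\}$. The functions $v$ and $\vartheta$ take each value $\pi/2+j\pi$ on the same set. In particular $v>-\pi/2$, and $\{v<\pi/2\}$ is the part of $U$ over the standard tube $\{\vartheta<\pi/2\}$. Off the axis, $(z,\theta,R,v,u)$ are global coordinates on $U$.

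\smallskip
\emph{Step 2. A spiral.}
There is a constant $b$ such that $|w|\le b\sqrt R$ on $B$. Choose a smooth nondecreasing function $\kappa$ which vanishes on $(-\infty,\pi/2]$ and satisfies
\[
\kappa(\pi)>b+1,\qquad\kappa(v+2\pi)>\kappa(v)+2b\quad\text{for }v\ge-\pi/2 .
\]
Put $k=\sqrt R\,\kappa(v)$. Locally this is a function of $(F,\mu)$, homogeneous of degree $\frac12$. Consider the map
\begin{equation}\label{eq:spiral}
(z,\theta,F,\mu,u)\longmapsto\bigl(z-k_F\operatorname{Im}u,\ \ \theta-k_\mu\operatorname{Im}u,\ \ F,\ \ \mu,\ \ u+k\bigr).
\end{equation}
It adds $\frac12(k\,d\operatorname{Im}u-\operatorname{Im}u\,dk)$ to $\lambda_\st(u)$. By Euler's identity $Fk_F+\mu k_\mu=\frac12k$, it subtracts the same form from $F\,dz+\mu\,d\theta$. Hence it preserves \eqref{eq:twist}.

\smallskip
\emph{Step 3. The image.}
We forget $v$, and read the right-hand side of \eqref{eq:spiral} as twisted coordinates on $ST\times\C$. This is legitimate whenever the new value of $G$, namely $\mu+\pi|u+k|^2$, is positive. There are three cases.
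\begin{itemize}
\item On $\{v<\pi/2\}$ we have $k=0$. The map is the inclusion, and it extends over the axis.
\item If $\pi/2\le v<\pi$, then $\mu>0$.
\item If $v\ge\pi$, then $|u+k|>\sqrt R$ on $B$, so $\pi|u+k|^2>R\ge|\mu|$.
\end{itemize}
We obtain a map $B\to ST\times\C$ which preserves the Liouville forms.

It remains to check injectivity. Only points of the axis are mapped to the axis. Two other points with the same image have the same $(F,\mu)$, so their values of $v$ differ by a multiple of $2\pi$. If these values were distinct, the values of $k$ would differ by more than $2b\sqrt R$, and so the values of $u+k$ would be distinct. Thus they agree, and then \eqref{eq:spiral} shows that the two points coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Theorem~\ref{thm:upper} applied to $\Delta_\ot$.

For (2), let $\rho_1\in(\pi/2,\pi)$ be the point at which $g=2\pi\rho\sin\rho$ attains its maximum $C^*$ on $[0,\pi]$, and put $m=f(\rho_1)/g(\rho_1)<0$. Since $\vartheta$ is increasing, $\rho_1$ is the smallest solution of $f=mg$ with $g>0$. Every solution satisfies $|\cot\rho|=2\pi|m|\rho$. Hence $|\cos\rho|$ increases along the solutions, and so does $g=|\cos\rho|/|m|$. Therefore Proposition~\ref{prop:embed} applies with $a=C^*$. Tightness follows because the standard contact structure is not overtwisted \cite{Nie,BEM}.
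\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:germ}]
Each rectangle has area $2C$. So (1) implies (2) by Theorem~\ref{thm:upper}. Next, (2) implies (3) by \cite{BvK,CMP}. Since the standard sphere has nonzero contact homology, (3) implies (4). Finally, the Reeb flow of $\alpha_\ot$ is complete. If $2C<C^*$, then Lemma~\ref{lem:basic}(2) and Theorem~\ref{thm:main}(2) embed the germ into the standard sphere. Thus (4) implies (1).
\end{proof}

The same two arguments apply to the disk $\{z=0,\ \vartheta\le\pi\}$ in any tube which contains it. They show that the critical area of its germ is the maximum of $g$ over the disk.

\section{Closed manifolds and holomorphic planes}\label{s:closed}

Let $(Y^{2m+1},\alpha)$ be closed, with $\xi=\ker\alpha$. Let $K=\sum\kappa_i\pi|w_i|^2$ with all $\kappa_i>0$. On the open subset $\{K<r_\alpha\}$ of $Y\times\C^n$ we use the contact form whose Hamiltonian is $r_\alpha-K$. Identify the level set $\{r_\alpha=1+K\}$ with $Y\times\C^n$. The contact form and its Reeb field then become
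\[
\alpha_K=(1+K)\alpha+\lambda_\st,\qquad R=R_\alpha-\sum2\pi\kappa_i\,\partial_{\arg w_i}.
\]
So the normal directions rotate negatively. This has two consequences.

For the first, identify $\ker\alpha_K$ with $\xi\oplus T\C^n$ by projecting along $R$. Then $d\alpha_K=(1+K)\,d\alpha\oplus d\lambda_\st$. Let $J_0$ be the cylindrical almost complex structure on the symplectization which is given on $\ker\alpha_K$ by $J_\xi\oplus i$, where $J_\xi$ is compatible with $d\alpha$.

\begin{lemma}\label{lem:max}
The function $|w|^2$ is weakly plurisubharmonic for $J_0$.
\end{lemma}

\begin{proof}
Put $\nu=K\alpha+\lambda_\st=\alpha_K-\alpha$. The forms $\nu$ and $-\frac14d|w|^2\circ J_0$ both vanish on $R$ and on the Liouville direction. On $\xi\oplus T\C^n$ they both equal $\lambda_\st$. Hence they coincide. Moreover, $\iota_Rd\nu=0$, and $d\nu=K\,d\alpha\oplus d\lambda_\st$ on $\xi\oplus T\C^n$. This is non-negative on complex lines.
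\end{proof}

For the second, suppose that $\alpha$ is nondegenerate and that $\kappa_i\cA(\gamma)\notin\Z$ for all $i$ and all closed orbits $\gamma$. Then the closed orbits of $R$ are the curves $\gamma\times\{0\}$, and they are nondegenerate. The $i$-th normal direction contributes $-2\lfloor\kappa_i\cA(\gamma)\rfloor-1$ to the Conley--Zehnder index. If the first Chern class vanishes on $\pi_2(Y)$, a plane asymptotic to $\gamma\times\{0\}$ therefore has Fredholm index
\begin{equation}\label{eq:index}
\mu_{CZ}(\gamma\times\{0\})+m+n-2=\mu_{CZ}(\gamma)+m-2-2\sum_i\lfloor\kappa_i\cA(\gamma)\rfloor .
\end{equation}
In particular, a plane of index $1$ in the symplectization of $Y$ keeps its index precisely when every $1/\kappa_i$ exceeds $\cA(\gamma)$. This is the threshold of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $Y\times D(a)\times\C^{n-1}$ is overtwisted. Then it contains a plastikstufe $\mathcal P$ \cite{BEM,CMP}. Since $\mathcal P$ is compact, it lies in $\{K<r_\alpha\}$ for some choice of $\kappa_1>1/a$ and $\kappa_2,\dots,\kappa_n>0$.

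We recall the argument of Albers and Hofer \cite{AH}. One takes the part of the symplectization below a hypersurface containing $\mathcal P$. One chooses a tame almost complex structure $J$ which makes this hypersurface convex, has a standard form near the core of $\mathcal P$, and is cylindrical at the negative end. The Bishop family of disks with boundary on $\mathcal P$ cannot be compact, and a nonconstant finite energy plane bubbles off at the negative end. The period of its asymptotic orbit is at most a constant $E$ determined by the restriction of the Liouville form to $\mathcal P$. In particular, we may fix $E$ before making small perturbations of $\alpha$ and the $\kappa_i$.

Closedness of the contact manifold is used in this argument only to confine the disks. In our situation, choose $b$ with $\mathcal P\subset\{|w|<b\}$. Over $\{|w|\ge b\}$, take the hypersurface to be a level set of $r_\alpha-K$, and take $J=J_0$. By Lemma~\ref{lem:max}, all the disks remain over the compact set $\{|w|\le b\}$. So the argument applies and produces a plane.

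Now perturb $\alpha$ and the $\kappa_i$ so that \eqref{eq:index} holds. Each contractible orbit $\gamma'$ of the perturbed form with $\cA(\gamma')\le E$ is close to a contractible orbit $\gamma$ of the original form. If the perturbation is small enough, then
\[
\mu_{CZ}(\gamma')\le\hat\mu(\gamma')+m<\hat\mu(\gamma)+m+1,\qquad\kappa_1\cA(\gamma')>\cA(\gamma)/a .
\]
By \eqref{eq:hyp} and \eqref{eq:index}, every plane with period at most $E$ has index less than $1$.

Choose the cylindrical part of $J$ generically over $\{|w|<b\}$. All closed orbits lie in this region, so every simple finite energy plane meets it. Such a plane is therefore regular and has index at least $1$ \cite{Dra}. Every finite energy plane covers a simple plane whose period is no larger. So there is no plane with period at most $E$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
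Since $Y_k$ contains $\Delta_\ot$, one implication is Theorem~\ref{thm:upper}. For the other we apply Theorem~\ref{thm:lower} with $m=1$ and $a=C^*$.

On a sphere $\{z=\mathrm{const}\}$, the contact structure has a section pointing along $\partial_\rho$ which vanishes only at the two poles. For odd $k$ these zeros have opposite signs, so the first Chern class vanishes.

The Reeb field is tangent to the tori $\{\rho=\mathrm{const}\}$ and is a multiple of $g'\partial_z-f'\partial_\theta$. The $z$-circle has infinite order in $\pi_1(Y_k)$. Hence a contractible closed orbit $\gamma$ is a $j$-fold cover of a $\theta$-circle at a critical point $\rho>0$ of $g$. At each such point $|g|\ge C^*$, so $\cA(\gamma)\ge jC^*$.

In a torus invariant frame, the linearized flow along $\gamma$ is a shear. This frame winds $\pm j$ times relative to a trivialization over a spanning disk. Therefore
\[
\hat\mu(\gamma)=\pm2j\le2\lfloor\cA(\gamma)/C^*\rfloor ,
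\]
which is \eqref{eq:hyp}.
\end{proof}

\end{document}
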